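# Every subspace of $L_1[0,1]$ without a copy of $L_1[0,1]$ has the weak fixed point property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a converse to Alspach's example. If a subspace $Y$ of $L_1[0,1]$, or of any uniformly monotone Banach lattice, fails the weak fixed point property for nonexpansive mappings, then $Y$ contains an isomorphic copy of $L_1[0,1]$. For subspaces of $L_1[0,1]$, no weaker isomorphic hypothesis guarantees the property. We also show that every nonreflexive Banach space can be renormed to fail the fixed point property. With a recent theorem of OpenAI, it follows that a Banach space is reflexive exactly when all of its equivalent norms have the fixed point property.

## Introduction

By theorems of Maurey [M] and of Dowling and Lennard [D-L], a subspace of $L_1=L_1[0,1]$ has the fixed point property exactly when it is reflexive, that is, when it contains no copy of $\ell_1$. We prove a counterpart for weakly compact sets, in which $L_1$ takes the place of $\ell_1$.

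Alspach [A] showed that $L_1$ fails the weak fixed point property, while Maurey established it for the reflexive subspaces and for $H^1$. Elton, Lin, Odell and Szarek [E-L-O-S] treated uniformly monotone lattices in which $\ell_1$ is not finitely representable. Domínguez Benavides and Japón [D-J] proved that a variable Lebesgue space fails the weak property just when it contains $L_1$ isometrically. This year OpenAI [O] proved that every reflexive space has the fixed point property, and Tanaka's note [T] extends the argument to give the weak property in every space with the Radon–Nikodým property.

Our main result, Theorem 5.2, says that a subspace of a uniformly monotone lattice has the weak fixed point property unless it contains $L_1$. Already for subspaces of $L_1$, containing no copy of $L_1$ is strictly weaker than the Radon–Nikodým property [B-R]. Theorem 5.3 shows that it is the best possible isomorphic hypothesis.

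We borrow three ideas. Composing averaged resolvents along a tree, switching one input at a time, comes from [O]. The recurrent point of section 1 is that of Barroso [Ba]. Reading equality in the triangle inequality pointwise goes back to Maurey. The new step is in sections 3 and 4: the maps built from a fixed point free mapping act pointwise on approximate fixed points, and this makes the vectors in the tree almost disjoint. A theorem of Enflo and Starbird then supplies the copy of $L_1$.

In section 6 we give a copy of $L_1$ inside $L_1$ that does have the weak fixed point property. In section 7 we return to the question about reflexivity recorded in [D-L].

## Preliminaries

Scalars are real and subspaces are closed. A Banach space has the fixed point property (FPP) if every nonexpansive self-map of a nonempty closed, bounded, convex subset has a fixed point. For the weak FPP we ask this only of weakly compact convex sets.

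A Banach lattice $E$ is *uniformly monotone* if for each $\varepsilon>0$ there is $\delta>0$ such that
$$0\le f\le g,\quad \|g\|\le 2,\quad \|g\|-\|f\|<\delta\quad\Longrightarrow\quad \|g-f\|<\varepsilon .$$
In $L_1$ we may take $\delta=\varepsilon$. Such a lattice is order continuous. By [L-T, Theorem 1.b.14], the closed ideal generated by a separable set can therefore be represented as an ideal in $L_1(\Omega,\mu)$, with $\mu$ a probability measure and
$$\|f\|_1\le\|f\|\le 2\|f\|_\infty .$$
Each functional is then integration against a measurable function, and $\|1_Bf\|\to0$ as $\mu(B)\to0$ for each $f$. In particular, uniformly bounded functions that are small in measure are small in norm.

We use the following results from [E-S].

**Theorem (Enflo–Starbird).** (a) *Let $S:L_1\to L_1(\mu)$ be a bounded operator. Let $\mathcal P_0,\mathcal P_1,\dots$ be successively finer finite partitions of $[0,1]$ into intervals, with mesh tending to $0$. If*
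$$\inf_d\int\max_{I\in\mathcal P_d}|S1_I|\,d\mu>0,$$
*then $S$ is an isomorphism on some subspace isomorphic to $L_1$.*

(b) *Each subspace of $L_1$ isomorphic to $L_1$ contains another such subspace that is complemented in $L_1$.*

Through Proposition 5.1, $Y$ is a subspace of a uniformly monotone lattice $E$, and $Y$ fails the weak FPP. Fix a weakly compact convex set $K\subset Y$ that is minimal invariant for a fixed point free nonexpansive map $T$. It is separable, and we scale so that $\operatorname{diam}K=1$. We replace $E$ by the closed ideal generated by $K$, represented as above. Put $d(z)=\|Tz-z\|$. The Goebel–Karlovitz lemma [G-K] states that
$$\text{for each } z\in K,\qquad \|u-z\|\to1\ \text{ as } d(u)\to0,\ u\in K. \tag{GK}$$

Fix a free ultrafilter $\mathcal U$ on $\mathbf N$. The symbols $\lim$ and $\operatorname{w-lim}$ denote limits and weak limits along $\mathcal U$. Our expressions depend on some of the indices $j,l,n,m$. For these, $\to$ refers to the iterated limit $\lim_j\lim_l\lim_n\lim_m$, always in this order. A family $u$ in $K$ is *almost fixed* if $d(u)\to0$.

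For families in $K$, write $[f,g,h]$ if $\|f-g\|+\|g-h\|-\|f-h\|\to0$. Uniform monotonicity, applied to $|f-h|\le|f-g|+|g-h|$, gives
$$[f,g,h]\quad\Longrightarrow\quad \big\|\,|f-g|+|g-h|-|f-h|\,\big\|\to0 . \tag{B}$$

## 1. A recurrent point

Call $G:K\to K$ *steady* if it is nonexpansive and, for some constant $M$, satisfies $\|Gu-u\|\le M\,d(u)$ for all $u\in K$. Compositions and convex combinations of steady maps are steady.

Let $\mathcal H_k$ consist of the steady maps $H$ with $d(Hz)\le1/k$ for all $z\in K$. It contains the resolvent $R_k$, defined by
$$R_kz=\tfrac1k z+(1-\tfrac1k)TR_kz .$$
Indeed, $R_k$ is nonexpansive, $d(R_kz)\le1/k$, and $\|R_ku-u\|\le(k-1)d(u)$.

The next lemma is essentially [Ba, Lemma 3.1]. We include a proof.

**1.1 Lemma.** *There are $x\in K$ and $H_n\in\mathcal H_n$ such that the sequence $v_n:=H_nx$ converges weakly to $x$.*

**Proof.** Let $D_k(z)$ be the weak closure of $\{Hz:H\in\mathcal H_k\}$, and put $F(z)=\bigcap_k\overline{\operatorname{co}}\,D_k(z)$. By weak compactness and separation, $F(z)$ is the closed convex hull of the nonempty set $\bigcap_kD_k(z)$.

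If $z'\in F(z)$, then $z'$ is a norm limit of points $Gz$ with $G$ steady. Since $HG\in\mathcal H_k$ whenever $H\in\mathcal H_k$, it follows that $F(z')\subset F(z)$. By Zorn's lemma there is a minimal set $F$ of the form $F(z)$, and $F(z')=F$ for all $z'\in F$.

Let $x$ be an extreme point of $F$. Then $F=F(x)$, so Milman's theorem puts $x$ in $\bigcap_kD_k(x)$. As $K$ is weakly metrizable, we can choose the $H_n$. ∎

We keep $x$, $H_n$ and $v_n$ fixed from now on.

## 2. Approximate fixed points take two values

Let $(z_i)$ be dense in $K$, and define the extended real functions $a=\inf_iz_i$ and $b=\sup_iz_i$. Every $z\in K$ satisfies $a\le z\le b$ almost everywhere. Put
$$\Omega_0=\{a<x<b\}.$$

**2.1 Lemma.** *If $u$ is almost fixed, then $\operatorname{dist}(u,\{a,b\}\cap\mathbf R)\to0$ in measure. The functions $a$ and $b$ are finite on $\Omega_0$, and $v_n\to x$ in measure off $\Omega_0$.*

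**Proof.** For $z,z'\in K$ we have
$$\left|\tfrac12(z+z')-u\right|\le\tfrac12|z-u|+\tfrac12|z'-u| .$$
By (GK) the norms of both sides tend to $1$, so their difference tends to $0$ in norm. This difference is the pointwise distance from $u$ to the complement of the open interval between $z$ and $z'$. Let $z,z'$ run through $(z_i)$. Since $a\le u\le b$ and $K$ is bounded in $L_1(\mu)$, the first assertion follows.

Where only one of $a,b$ is finite, $v_n$ therefore converges to that one in measure. By uniform integrability $x$ equals it there, so this set misses $\Omega_0$.

Off $\Omega_0$ we have $x=a$ or $x=b$. On each of these two sets $v_n-x$ has constant sign and is weakly null, so it tends to $0$ in $L_1$-norm. ∎

**2.2 Lemma.** *We have $\mu(\Omega_0)>0$. For each $\varepsilon>0$ there is $N\ge2$ such that*
$$\lim_{n_1}\cdots\lim_{n_N}\Big\|x-\frac1N\sum_{k=1}^Nv_{n_k}\Big\|<\varepsilon .$$

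**Proof.** We first claim that
$$\sup_n\big\|1_{\{|v_n-x|>M\}}(v_n-x)\big\|\longrightarrow0\quad\text{as }M\to\infty .$$
Otherwise, along a subsequence, there are sets $B_n$ with $\mu(B_n)\to0$ and $\|1_{B_n}(v_n-x)\|\ge\eta>0$. Let $\delta$ correspond to $\eta/2$ in the definition of uniform monotonicity, and fix $l$ with $\|x-v_l\|>1-\delta$.

For $g\in E^*$ the set $g\cdot(K-K)$ is weakly compact in $L_1(\mu)$, hence uniformly integrable. Thus $1_{\Omega\setminus B_n}(v_n-v_l)$ tends weakly to $x-v_l$, and its norm eventually exceeds $1-\delta$. Since $\|v_n-v_l\|\le1$, we get $\|1_{B_n}(v_n-v_l)\|<\eta/2$ for large $n$. But $\|1_{B_n}(v_l-x)\|\to0$, a contradiction.

Given $\varepsilon\in(0,1]$, truncation now gives $v_n-x=f_n+r_n$ with $|f_n|\le M$ and $\|r_n\|\le\varepsilon/4$. If $\Omega_0$ were null, then $f_n$ would tend to $0$ in measure, and so in norm. This contradicts $\|v_n-x\|\to1$.

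Let $f$ be the weak-star limit of $(f_n)$ in $L_\infty(\mu)$ along $\mathcal U$. It is also the weak limit in $E$, so $\|f\|\le\varepsilon/4$. The average of $f_{n_1}-f,\dots,f_{n_N}-f$ is bounded by $2M$, and the iterated limit of its squared $L_2$-norm is at most $4M^2/N$. For large $N$, the iterated limit of its norm in $E$ is therefore below $\varepsilon/2$. ∎

For families of measurable functions, write $F\lesssim G$ if $(F-G)^+\to0$ in measure on $\Omega_0$. The next lemma lets us discard an auxiliary index.

**2.3 Lemma.** *Let $k$ be one of the indices. Suppose that $F$, $G$ and the almost fixed family $t$ do not depend on $k$. If $F\lesssim G+2|v_k-t|$, then $F\lesssim G$.*

**Proof.** Work on $\Omega_0$ and put $p=(x-a)/(b-a)$, so that $0<p<1$. Let $\chi_k$ and $\tau$ be the indicators of $\{v_k>x\}$ and $\{t>x\}$. By Lemma 2.1, $\chi_k-(v_k-a)/(b-a)\to0$ in measure, so $\chi_k\to p$ weak-star. By the same lemma, $|v_k-t|\,1_{\{\chi_k=\tau\}}\to0$ in measure.

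Fix $\eta>0$ and let $B=\{F>G+\eta\}$. The hypothesis gives $\mu(B\cap\{\chi_k=\tau\})\to0$. This measure equals
$$\int \big(1_B\tau\,\chi_k+1_B(1-\tau)(1-\chi_k)\big)\,d\mu .$$
The limits taken before the limit in $k$ replace $1_B\tau$ and $1_B(1-\tau)$ by weak-star limits that do not depend on $k$. The limit in $k$ then replaces $\chi_k$ by $p$. Hence $\int_B\min(p,1-p)\,d\mu\to0$, and so $\mu(B)\to0$. ∎

## 3. Nonexpansive maps that act pointwise

Let $s,\theta\ge0$ with $s+\theta\le1$. We say that $W:K\times K\to K$ *has weights* $(s,\theta)$ if there is $M$ such that, for all points of $K$,
$$\|W(z,z')-W(w,w')\|\le s\|z-w\|+\theta\|z'-w'\|,$$
$$\|W(z,z')-u\|\le s\|z-u\|+\theta\|z'-u\|+1-s-\theta+M\,d(u).$$

The projection $(z,z')\mapsto z$ has weights $(1,0)$. Suppose that $W$ has weights $(s,\theta)$, that $H$ is steady and $q\in K$, and that $\sigma,\tau\ge0$ with $\sigma+\tau\le1$. The triangle inequality and $\operatorname{diam}K=1$ show that
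$$(z,z')\longmapsto W\big(H(\sigma z+\tau z'+(1-\sigma-\tau)q),\,z'\big) \tag{1}$$
has weights $(s\sigma,\ s\tau+\theta)$.

**3.1 Proposition.** *Let $W$ be a fixed map with weights $(s,\theta)$. Let $u$ and $u'$ be almost fixed families depending only on $j$ and $l$. Then*

(i) $|W(u,v_n)-W(v_n,v_n)|\lesssim|u-v_n|$;

(ii) $|W(u,v_n)-W(u',v_n)|\lesssim|u-u'|$.

**Proof.** Let $w$ be either $v_n$ or $v_m$, and put $f=W(u,v_n)$ and $g=W(w,v_n)$. Then $\|f-g\|\le s$. We check that $[g,f,u]$ and $[f,g,w]$.

First, $\|f-u\|\le1-s+M\,d(u)$. The point $q=\operatorname{w-lim}_n\operatorname{w-lim}_m g$ lies in $K$ and does not depend on $u$. By weak lower semicontinuity,
$$\lim_n\lim_m\|g-u\|\ge\|q-u\|,$$
and $\|q-u\|\to1$ by (GK). Thus $[g,f,u]$.

If $w=v_m$, then $\|g-w\|\le1-s+M\,d(v_m)$, and $\lim_m\|f-v_m\|=1$ by (GK). If $w=v_n$, then $\|g-w\|\le1-s-\theta+M\,d(v_n)$, while
$$\lim_n\|f-v_n\|\ge\lim_n\|W(u,x)-v_n\|-\theta=1-\theta .$$
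In both cases $[f,g,w]$.

Applying (B) to the two relations and adding, we obtain
$$2|f-g|\lesssim\big(|f-w|-|f-u|\big)+\big(|g-u|-|g-w|\big)\le2|u-w| .$$
For $w=v_n$ this is (i). For $w=v_m$ we apply it to both $u$ and $u'$, and get
$$|W(u,v_n)-W(u',v_n)|\lesssim|u-u'|+2|v_m-u| .$$
Lemma 2.3 removes the last term. ∎

## 4. Almost disjoint increments

Let $W$ have weights $(s,\theta)$. Given $j\in\mathbf N$, $\sigma\in[0,1]$ and $q,z\in K$, define $Uw=H_j(\sigma w+(1-\sigma)q)$ and
$$\Delta^-=\operatorname*{w-lim}_n\big[W(v_n,v_n)-W(Uv_n,v_n)\big],$$
$$\Delta^+=\operatorname*{w-lim}_n\big[W(Uv_n,v_n)-W(Uz,v_n)\big].$$
Put
$$\gamma_j(W)=\sup_{\sigma,q,z}\int_{\Omega_0}|\Delta^-|\wedge|\Delta^+|\,d\mu .$$

**4.1 Proposition.** $\lim_j\gamma_j(W)=0$.

**Proof.** For each $j$ choose $\sigma_j,q_j,z_j$ that come within $1/j$ of the supremum. Write $U_j$ and $\Delta_j^\pm$ for the resulting objects, and put
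$$y_j=U_jz_j,\qquad S=W(U_jv_n,v_n).$$
All values of $U_j$ satisfy $d\le1/j$, so $y_j$ and $U_jv_l$ are almost fixed.

For each fixed $j$, the maps $(z,z')\mapsto W(U_jz,z')$ and $(z,z')\mapsto U_jz$ have weights, by (1). Apply Proposition 3.1(i) to them with $u=v_l$:
$$|S-W(U_jv_l,v_n)|\lesssim|v_l-v_n|,\qquad |U_jv_l-U_jv_n|\lesssim|v_l-v_n| .$$
Next apply Proposition 3.1 to $W$ itself, with $u=U_jv_l$ and $u'=y_j$:
$$|W(U_jv_l,v_n)-W(v_n,v_n)|\lesssim|U_jv_l-v_n|,$$
$$|W(U_jv_l,v_n)-W(y_j,v_n)|\lesssim|U_jv_l-y_j| .$$
Combining these four estimates gives
$$|S-W(v_n,v_n)|\lesssim|U_jv_n-v_n|+2|v_l-v_n|,$$
$$|S-W(y_j,v_n)|\lesssim|U_jv_n-y_j|+2|v_l-v_n| .$$
By Lemma 2.3, with $k=l$ and $t=v_n$, the terms $2|v_l-v_n|$ may be dropped.

On $\Omega_0$, division by $b-a$ makes the remaining functions uniformly bounded. Let $P_j$ and $Q_j$ be the weak-star limits in $n$ of
$$\frac{|U_jv_n-v_n|}{b-a}\qquad\text{and}\qquad\frac{|U_jv_n-y_j|}{b-a}.$$
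Passing to weak limits in $n$, we find that
$$|\Delta_j^-|\lesssim(b-a)P_j,\qquad|\Delta_j^+|\lesssim(b-a)Q_j . \tag{2}$$

It remains to show that $P_j$ and $Q_j$ are almost disjoint. Let $f$ be either $y_j$ or $U_jv_n$. For fixed $j$ we have
$$\|f-U_jv_l\|\le\sigma_j,\qquad\lim_l\|U_jv_l-v_l\|\le1-\sigma_j,\qquad\lim_l\lim_n\|f-v_l\|=1 .$$
The last equality is (GK), applied to $y_j$ or to $\operatorname{w-lim}_nU_jv_n$. Hence $[f,U_jv_l,v_l]$. With $D=|U_jv_l-v_l|$, (B) gives
$$|f-U_jv_l|\lesssim|f-v_l|-D\le b-a-D .$$
Using both choices of $f$, we get $|U_jv_n-y_j|\lesssim2(b-a-D)$.

By Lemma 2.1, both $U_jv_l$ and $v_l$ approach $\{a,b\}$ in measure. So $D(b-a-D)\to0$ in measure on $\Omega_0$. Therefore
$$\int_{\Omega_0}P_jQ_j\,d\mu=\lim_l\lim_n\int_{\Omega_0}\frac{|U_jv_l-v_l|\,|U_jv_n-y_j|}{(b-a)^2}\,d\mu\longrightarrow0 .$$
By (2), $|\Delta_j^-|\wedge|\Delta_j^+|\to0$ in measure on $\Omega_0$. The vectors $\Delta_j^\pm$ lie in the uniformly integrable set $K-K$, so the integrals tend to $0$ as well. ∎

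## 5. Subspaces that fail the weak FPP contain $L_1$

For $W$ with weights $(s,\theta)$ and $y\in K$, put
$$\Delta(W,y)=\operatorname*{w-lim}_n\big[W(v_n,v_n)-W(y,v_n)\big].$$
This vector belongs to $Y$, has norm at most $s$, and is $s$-Lipschitz in $y$.

**5.1 Proposition.** *There are an operator $A:L_1\to Y$ with $\|A\|\le1$ and successively finer finite partitions $\mathcal P_d$ of $[0,1]$ into intervals, with mesh tending to $0$, such that*
$$\inf_d\int\max_{I\in\mathcal P_d}|A1_I|\,d\mu>0 .$$

**Proof.** By Lemmas 2.1 and 2.2 we can fix $c$ with
$$0<c<\lim_j\int_{\Omega_0}|x-v_j|\,d\mu .$$
Choose $\varepsilon_d>0$ with $\sum_{d\ge0}\varepsilon_d\le c/4$, and let $N_d$ correspond to $\varepsilon_d$ in Lemma 2.2. Put $s_0=1$ and $s_{d+1}=s_d/N_d$. Let $\mathcal P_d$ divide $[0,1]$ into intervals of length $s_d$.

To each $I\in\mathcal P_d$ we attach a map $W_I$ with first weight $s_d$, and an index $j_I$ such that
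$$\gamma_{j_I}(W_I)\le s_d\varepsilon_d/N_d . \tag{3}$$
We write $\Delta_I=\Delta(W_I,v_{j_I})$.

For $I=[0,1]$, take $W_I(z,z')=z$. Choose $j_I$ so that (3) holds and $\Delta_I=x-v_{j_I}$ satisfies $\int_{\Omega_0}|\Delta_I|\,d\mu>c$.

Suppose that $W=W_I$ and $j=j_I$ have been chosen for some $I\in\mathcal P_d$. Let $N=N_d$, and let $I_1,\dots,I_N$ be the intervals of $\mathcal P_{d+1}$ inside $I$. Successively for $k=1,\dots,N$, define
$$W_{I_k}(z,z')=W\Big(H_j\Big(\frac{y_1+\dots+y_{k-1}+z+(N-k)z'}{N}\Big),\,z'\Big),$$
then choose $j_{I_k}$ and put $y_k=v_{j_{I_k}}$.

By (1), $W_{I_k}$ has first weight $s_{d+1}$, and it depends only on the earlier choices. By Proposition 4.1, the indices $j_{I_k}$ for which (3) holds form a set in $\mathcal U$. Lemma 2.2 therefore lets us make the choices so that also
$$\Big\|x-\frac1N\sum_{k=1}^Ny_k\Big\|\le\varepsilon_d .$$

Put
$$U_kw=H_j\Big(\frac{y_1+\dots+y_k+(N-k)w}{N}\Big),\qquad0\le k\le N .$$
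Then
$$\Delta_{I_k}=\operatorname*{w-lim}_n\big[W(U_{k-1}v_n,v_n)-W(U_kv_n,v_n)\big].$$
Since $H_j$ is steady, $\|U_0v_n-v_n\|\to0$ as $n\to\infty$. The map $U_N$ has a constant value $y'$, and $\|y'-v_j\|\le\varepsilon_d$ because $v_j=H_jx$. The sum of the $\Delta_{I_k}$ telescopes to $\Delta(W,y')$, so
$$\Big\|\Delta_I-\sum_{k=1}^N\Delta_{I_k}\Big\|\le s_d\varepsilon_d . \tag{4}$$

For $0<k<N$, the sums $\sum_{i\le k}\Delta_{I_i}$ and $\sum_{i>k}\Delta_{I_i}$ are the vectors $\Delta^-$ and $\Delta^+$ of section 4. Here $\sigma=(N-k)/N$, the point $q$ is the average of $y_1,\dots,y_k$, and $z$ is the average of $y_{k+1},\dots,y_N$. Thus
$$m_k:=\Big|\sum_{i\le k}\Delta_{I_i}\Big|\wedge\Big|\sum_{i>k}\Delta_{I_i}\Big|\qquad\text{satisfies}\qquad\int_{\Omega_0}m_k\,d\mu\le\gamma_j(W).$$
Put $m_0=m_N=0$. At a point where the total sum is nonzero, consider the first $k$ with $|\sum_{i\le k}\Delta_{I_i}|\ge|\sum_{i>k}\Delta_{I_i}|$. There the total sum has modulus at most $m_{k-1}+|\Delta_{I_k}|+m_k$. Hence, pointwise,
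$$\Big|\sum_k\Delta_{I_k}\Big|\le\max_k|\Delta_{I_k}|+\sum_km_k .$$
Together with (3) and (4), this yields
$$\int_{\Omega_0}\Big(|\Delta_I|-\max_k|\Delta_{I_k}|\Big)^+d\mu\le2s_d\varepsilon_d .$$
There are $1/s_d$ intervals in $\mathcal P_d$. Summing over them and using induction, we get
$$\int_{\Omega_0}\max_{I\in\mathcal P_d}|\Delta_I|\,d\mu\ \ge\ c-2\sum_{e<d}\varepsilon_e . \tag{5}$$

For $I\in\mathcal P_d$ define
$$A1_I=\lim_{e\to\infty}\ \sum_{J\in\mathcal P_e,\ J\subset I}\Delta_J .$$
By (4) the limit exists in norm, and $\|A1_I-\Delta_I\|\le s_d\sum_{e\ge d}\varepsilon_e$. The assignment is additive and $\|A1_I\|\le|I|$. So $A$ extends to an operator from $L_1$ into $Y$ of norm at most $1$. Finally, (5) gives
$$\int\max_{I\in\mathcal P_d}|A1_I|\,d\mu\ge c-2\sum_{e<d}\varepsilon_e-\sum_{e\ge d}\varepsilon_e\ge\frac c2 .\qquad∎$$

**5.2 Theorem.** *Let $Y$ be a subspace of a uniformly monotone Banach lattice, for instance of $L_1[0,1]$ with its usual norm. If no subspace of $Y$ is isomorphic to $L_1[0,1]$, then $Y$ has the weak fixed point property.*

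**Proof.** Suppose that $Y$ fails the weak FPP. Let $A$ be as in Proposition 5.1, and let $J$ be the inclusion of $E$ in $L_1(\mu)$. By part (a) of the Enflo–Starbird theorem, $JA$ is an isomorphism on a subspace $Z$ isomorphic to $L_1$. Then $A$ is also bounded below on $Z$, and $A(Z)$ is a copy of $L_1$ in $Y$. ∎

**5.3 Theorem.** *For a subspace $Y$ of $L_1[0,1]$, conditions* (i) *and* (ii) *are equivalent.*

(i) *$Y$ contains no isomorphic copy of $L_1[0,1]$.*

(ii) *Every subspace of $L_1[0,1]$ isomorphic to $Y$ has the weak fixed point property.*

**Proof.** Theorem 5.2 shows that (i) implies (ii). If (i) fails, part (b) of the Enflo–Starbird theorem shows that $Y$ is isomorphic to $Z\oplus_1L_1$ for some subspace $Z$ of $Y$. This sum embeds isometrically in $L_1$, and it fails the weak FPP by [A]. ∎

## 6. There is a copy of $L_1$ in $L_1$ with the weak FPP

Condition (ii) of Theorem 5.3 cannot be stated for $Y$ alone. For $0<\varepsilon<1$, let
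$$Y=\{f(s)+\varepsilon f(t):f\in L_1\}\subset L_1([0,1]^2).$$
The Banach–Mazur distance from $Y$ to $L_1$ is at most $(1+\varepsilon)/(1-\varepsilon)$.

Suppose that $Y$ fails the weak FPP, and write $v_n=f_n(s)+\varepsilon f_n(t)$ for the sequence of section 1. Then $(f_n)$ is weakly convergent and has no norm convergent subsequence. Pass to a subsequence generating a Young measure $(\nu_s)$. This means that $\varphi(f_n)\to\int\varphi\,d\nu_s$ weak-star for every $\varphi\in C_0(\mathbf R)$. Since $(f_n)$ is uniformly integrable and not norm convergent, $\nu_s$ is not a point mass for $s$ in some set $B$ of positive measure.

Testing against product functions shows that the pairs $(f_n(s),f_n(t))$ generate $\nu_s\otimes\nu_t$. So $(v_n)$ generates the law of $\xi+\varepsilon\eta$, where $\xi$ and $\eta$ are independent with laws $\nu_s$ and $\nu_t$. On $B\times B$ the support of this law has at least three points. Lemma 2.1, applied to this subsequence, allows only two. Hence $Y$ has the weak FPP.

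Our proof of Theorem 5.2 uses the lattice norm in an essential way. We do not know whether a subspace of $L_1$ containing no copy of $L_1$ has the weak FPP in every equivalent norm.

## 7. An old question revisited

Dowling and Lennard listed both implications between reflexivity and the FPP as open. Reflexivity implies the FPP by [O], and the converse is false by Lin [L]. The converse does hold if all equivalent norms are allowed. The linear part of the map below is a diagonal operator of the kind used by Fonf, Lin and Wojtaszczyk [F-L-W1, F-L-W2]. We add only the choice of norm and of invariant set.

**7.1 Proposition.** *Every nonreflexive Banach space $X$ has an equivalent norm for which some closed, bounded, convex set admits a fixed point free affine map that strictly decreases distances.*

**Proof.** By [P], $X$ contains a basic sequence that is not boundedly complete. After rescaling and discarding terms, we have a basic sequence $(e_k)$ whose partial sums $s_n=e_1+\dots+e_n$ are bounded but do not converge.

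On its closed span $Z$, let $Q_n$ delete the first $n$ coordinates, and put $|z|=\sup_{n\ge0}\|Q_nz\|$. Then $\|z\|\le|z|\le\kappa\|z\|$ for some $\kappa$. The formula $\inf_{z\in Z}(|z|+\kappa\|w-z\|)$ extends $|\cdot|$ to an equivalent norm on $X$.

Let $C$ be the closed convex hull of $(s_n)$. The map $z\mapsto s_n+Q_nz$ sends $s_m$ to $s_{\max(m,n)}$, so it preserves $C$. The same is true of
$$Sz=\sum_{n\ge1}2^{-n}(s_n+Q_nz).$$
Since $|Q_nz|\le|z|$ and $|Q_nz|\to0$, we have $|Sz-Sw|<|z-w|$ whenever $z\ne w$. A fixed point $\sum a_ke_k$ would satisfy
$$a_k=2^{1-k}+(1-2^{1-k})a_k$$
for every $k$. Then every $a_k$ would equal $1$, which is impossible. ∎

Together with [O], this gives a form of the Maurey–Dowling–Lennard theorem valid in all Banach spaces.

**7.2 Theorem.** *A Banach space is reflexive if and only if it has the fixed point property in every equivalent norm.*
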